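\documentclass{amsart}

\begin{document}

\newcommand{\nc}{\newcommand}

\nc{\pr}{\noindent{\em Proof. }}
\nc{\R}{\mathbb R}
\nc{\C}{\mathbb C}
\nc{\Z}{\mathbb Z}
\nc{\OO}{\mathcal O}
\nc{\NN}{\mathcal N}
\nc{\eps}{\varepsilon}
\nc{\curl}{\operatorname{curl}}
\nc{\dv}{\operatorname{div}}
\nc{\id}{\operatorname{id}}
\nc{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Anisotropic periodic Maxwell operators]{Absolute continuity of the spectrum for anisotropic periodic Maxwell operators and elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Maxwell operator of a periodic anisotropic medium in $\R^3$ has purely absolutely continuous spectrum if the permittivity and the permeability are analytic and, up to scalar factors of any size, close to two constant non-proportional tensors. No symmetry is assumed. Similar results hold for media with scalar impedance, for elastic crystals and for Dirac operators with variable metrics. They follow from a theorem on elliptic systems whose principal symbol is close to a constant one with square-free determinant.
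\end{abstract}

\maketitle

\section*{Introduction}

A periodic medium is expected to have no bound states, so that the operator which governs it has purely absolutely continuous spectrum. Thomas \cite{Th} proved this for the Schr\"odinger operator. His method was later applied to magnetic potentials \cite{BSu,So}, to variable metrics in the plane \cite{M1} and to the Maxwell operator in isotropic media \cite{M2}.

The case of anisotropic media in three dimensions is a long-standing open problem (see \cite{K2,K3}). Here the leading coefficients are variable in an essential way. In Thomas' method one inverts the operator at a quasimomentum with a large imaginary part $\tau$, and a change of size $\delta$ in the leading coefficients exceeds the available lower bound by a factor of at least $\delta\tau$. Thus even a weak anisotropic modulation is not a small perturbation. Friedlander \cite{Fr} treated variable metrics by another argument, for scalar operators with a reflection symmetry. Some regularity is necessary, since eigenvalues do occur for H\"older continuous coefficients \cite{Fi,De}. As far as we know, absolute continuity has not been established for any open set of anisotropic electromagnetic or elastic media.

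In this paper we solve the problem for weakly modulated analytic crystals. We prove that the Maxwell spectrum is absolutely continuous at all frequencies if the permittivity and the permeability, divided by analytic scalar functions, are close in an analytic norm to two constant non-proportional tensors (Theorem \ref{maxwell}). The scalar functions need not be close to constants. The same is true if the two quotients coincide and are close to one constant tensor (Corollary \ref{imped}), and there is an analogous result for elasticity (Theorem \ref{elast}). We do not solve the problem in full. Large or non-analytic variations of the anisotropy are not covered, and neither are birefringent perturbations of a non-birefringent medium.

We extend the Maxwell equations to an elliptic system, as in \cite{BS}, but we alter the extension so that its characteristics become simple. For systems of this kind we prove a general result, Theorem \ref{main}. In its proof the plane waves of Thomas are replaced by waves whose phases come from complex invariant tori. Such tori were used in non-selfadjoint spectral problems in dimension two by Melin and Sj\"ostrand \cite{MS} and by Hitrik, Sj\"ostrand and V\~u Ng\d{o}c \cite{HSV}. We need a torus over every point of a closed curve of characteristic directions. This can be arranged in dimension three because complex resonances have real codimension two.

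\section{Setup}\label{setup}

Fix a lattice $\Gamma\subset\R^3$. For $r>0$ let $T_r=\{x\in\C^3:|{\rm Im}\,x|<r\}$. We denote by $\OO_r$ the space of bounded holomorphic $\Gamma$-periodic functions on $T_r$, with scalar, vector or matrix values, and by $|\cdot|_r$ the supremum norm. The products $\zeta\cdot\zeta'$ and $\zeta\times\zeta'$ on $\C^3$ are bilinear, and $D=-i\nabla$.

Let $\eps(x)$ and $\mu(x)$ be smooth periodic real symmetric positive definite $3\times3$ matrices. The Maxwell operator
$$
\mathcal M(E,H)=(i\eps^{-1}\curl H,\,-i\mu^{-1}\curl E)
$$
is selfadjoint in the subspace of $L^2(\R^3,\eps\,dx)\oplus L^2(\R^3,\mu\,dx)$ given by the conditions $\dv\eps E=\dv\mu H=0$ (see \cite{BS}).

Let $\eps_0,\mu_0$ be constant real symmetric positive definite matrices. We call $(\eps,\mu)$ an {\em $(r,\delta)$-modulation} of $(\eps_0,\mu_0)$ if
\begin{equation}\label{class}
\eps=a\hat\eps,\qquad \mu=b\hat\mu,\qquad |\hat\eps-\eps_0|_r\le\delta,\qquad |\hat\mu-\mu_0|_r\le\delta,
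\end{equation}
where $\hat\eps,\hat\mu\in\OO_r$, the scalar functions $a,b$ are positive on $\R^3$, and $a^{\pm1},b^{\pm1}\in\OO_r$. The norms of $a^{\pm1}$ and $b^{\pm1}$ are not restricted.

More generally, we shall study $N\times N$ systems
\begin{equation}\label{L}
L=L(x,D)=\sum_{|\alpha|\le m}L_\alpha(x)D^\alpha,\qquad m\geq1,
\end{equation}
with periodic coefficients. We write
$$
P(x,\zeta)=\sum_{|\alpha|=m}L_\alpha(x)\zeta^\alpha,\qquad p(x,\zeta)=\det P(x,\zeta).
$$
The system is elliptic if $p(x,\xi)\ne0$ for real $x$ and real $\xi\ne0$. A polynomial is square-free if it has no repeated irreducible factor over $\C$. For general systems a linear change of variables allows us to take $\Gamma=2\pi\Z^3$, and we do so in Lemma \ref{basis} and in the proofs of Theorems \ref{main} and \ref{ext}.

\section{Floquet theory and a completeness criterion}\label{floquet}

Let $\mathbb T=\R^3/\Gamma$, with the Haar measure of mass one. For $k\in\C^3$ put
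$$
L(k)=L(x,D+k):H^m(\mathbb T,\C^N)\rightarrow L^2(\mathbb T,\C^N).
$$
We use two standard consequences of the analytic dependence of $L(k)$ on $k$.

\begin{proposition}\label{thomas}{\bf (\cite{Th}; \cite{K1}, Chapter 4; \cite{FS})}
Let $L$ be an elliptic system with smooth periodic coefficients.

(i) If $L(k)$ is invertible for some $k\in\C^3$, then the equation $Lu=0$ has no nonzero solution in $L^2(\R^3,\C^N)$.

(ii) If $L$ is selfadjoint in $L^2(\R^3,\C^N)$ with a smooth periodic positive definite weight, then $L$ has no singular continuous spectrum.
\end{proposition}

We shall invert $L(k)$ by exhibiting a complete family of functions in its range. The next lemma proves completeness. It involves only the differences of the exponents $\Phi_n$, so the exponents themselves may be very large.

\begin{lemma}\label{basis}
For every $r>0$ there is $\beta(r)>0$ with the following property. Let $\Phi_n\in\OO_r$ be scalar functions and $Q_n\in\OO_r$ be $N\times N$ matrices, $n\in\Z^3$. Suppose that $\Phi_n=0$ for all but finitely many $n$, and that
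$$
|\Phi_n-\Phi_{n'}|_r\le\beta(r)|n-n'|,\qquad |Q_n|_r\le\beta(r).
$$
Then the columns of the matrices $e^{in\cdot x+\Phi_n}(I+Q_n)$ span a dense subspace of $L^2(\mathbb T,\C^N)$.
\end{lemma}

\pr
The Fourier coefficients of $f\in\OO_r$ satisfy $|\hat f(l)|\le e^{-r|l|}|f|_r$. For $0\le t\le1$ define operators between $\ell^2(\Z^3,\C^N)$ and $L^2(\mathbb T,\C^N)$ by
$$
U_tc=\sum_ne^{in\cdot x+t\Phi_n}(I+tQ_n)c_n,\qquad (V_tu)_n=\int_{\mathbb T}e^{-in\cdot x-t\Phi_n}u\,dx .
$$
If all $\Phi_n$ vanish, they are bounded by the Schur test, and the $\Phi_n$ change them by operators of finite rank. So they are bounded and norm continuous in $t$.

The $(n',n)$ entry of $V_tU_t-I$ is the Fourier coefficient with index $n'-n$ of the function $e^{t(\Phi_n-\Phi_{n'})}(I+tQ_n)-I$. With $\beta=\beta(r)$ the Schur test gives
$$
\|V_tU_t-I\|\le\sum_{l\in\Z^3}e^{-r|l|}\left((1+\beta)e^{\beta|l|}-1\right),
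$$
which is less than $1$ for small $\beta$. Hence every $U_t$ is injective with closed range, and its index does not depend on $t$. Since $U_0$ is unitary, $U_1$ is surjective.

\qed

\section{The Maxwell operator: extension to an elliptic system}\label{extension}

For a symmetric matrix function $\gamma$ and a constant symmetric matrix $G$ put
$$
\mathcal D(\gamma,G)=\left(
\begin{array}{cc}
\curl & -G\nabla\\
\dv\gamma & 0
\end{array}\right).
$$
This operator acts on pairs $(E,\varphi)$ made of a vector field and a function. The adjugate of the matrix of $E\mapsto\zeta\times E$ is $\zeta\zeta^T$. Therefore the determinant of the principal symbol of $\mathcal D(\gamma,G)$ is
\begin{equation}\label{det}
(\zeta\cdot\gamma\zeta)(\zeta\cdot G\zeta).
\end{equation}

The usual elliptic extension of $\mathcal M$ (see \cite{BS}) is
$$
\mathcal S(E,\varphi,H,\psi)=i\left(\eps^{-1}\curl H+\nabla\varphi,\ \dv\eps E,\ -\mu^{-1}\curl E+\nabla\psi,\ \dv\mu H\right).
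$$
It is selfadjoint for the weight ${\rm diag}(\eps,1,\mu,1)$, and $\mathcal M$ is its part in a reducing subspace. By Proposition \ref{thomas}(ii), $\mathcal M$ has no singular continuous spectrum.

All characteristics of $\mathcal S$ are multiple, so we use a different extension to exclude eigenvalues. For $\omega\in\R$ and constant positive definite matrices $G_1,G_2$ let
\begin{equation}\label{Lomega}
L_\omega(E,\varphi,H,\psi)=\left(
\begin{array}{c}
\curl E-G_1\nabla\varphi-i\omega\mu H\\
a^{-1}\dv\eps E\\
\curl H-G_2\nabla\psi+i\omega\eps E\\
b^{-1}\dv\mu H
\end{array}\right).
\end{equation}
If $\mathcal M(E,H)=\omega(E,H)$, then $L_\omega(E,0,H,0)=0$. The principal part of $L_\omega$ is that of $\mathcal D(\hat\eps,G_1)\oplus\mathcal D(\hat\mu,G_2)$. It does not involve $\omega$, $a$ or $b$.

\section{The characteristic curve of the unperturbed symbol}\label{unperturbed}

Let $P_0(\zeta)=\sum_{|\alpha|=m}L^0_\alpha\zeta^\alpha$ be a constant elliptic symbol such that $p_0=\det P_0$ is square-free.

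\begin{lemma}\label{curve}
There is $e_0\in\R^3$ such that $S=\{s\in\R^3:p_0(s+ie_0)=0\}$ is a nonempty compact smooth curve, possibly disconnected, with the following properties. Let $s\in S$, let $\mathbf t$ be a unit tangent vector and $\NN_s\subset\R^3$ the normal plane at $s$, and let $\zeta=s+ie_0$. Then

(i) the map $y\mapsto\nabla p_0(\zeta)\cdot y$ is a bijection of $\NN_s$ onto $\C$;

(ii) $\mathbf t\cdot\nabla^2p_0(\zeta)\mathbf t\ne0$.
\end{lemma}

\pr
Every complex linear form has a nonzero real zero in $\R^3$. By ellipticity $p_0$ has no linear factor. A reduced plane projective curve that contains no line meets its Hessian in finitely many points (see \cite{Fis}, Section 4.5). Hence the matrix $\nabla^2p_0$ is invertible on the cone $\{p_0=0\}$ outside finitely many complex lines through the origin. Let $\mathcal V$ be the rest of the cone. Euler's identity
\begin{equation}\label{euler}
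\nabla^2p_0(\zeta)\zeta=(mN-1)\nabla p_0(\zeta)
\end{equation}
shows that $\mathcal V$ is a complex surface, with tangent plane $\Pi=\{v:\nabla p_0(\zeta)\cdot v=0\}$ at $\zeta$.

The imaginary parts of the removed lines form a null set in $\R^3$. By Sard's theorem we can choose $e_0\neq0$ outside this set so that it is a regular value of ${\rm Im}:\mathcal V\rightarrow\R^3$. Then $S$ is a smooth curve and $\Pi\cap\R^3=\R\mathbf t$, which gives (i). The curve is compact by ellipticity. For a real $\xi$ not parallel to $e_0$ the polynomial $z\mapsto p_0(\xi+ze_0)$ has a nonreal root, so $S$ is nonempty by homogeneity.

The vectors $\zeta$ and $\mathbf t$ span $\Pi$, because $p_0(\zeta)=0\ne p_0(\mathbf t)$. By (\ref{euler}), $\zeta$ is orthogonal to $\Pi$ for the bilinear form $\nabla^2p_0(\zeta)$. If (ii) failed, this nondegenerate form on $\C^3$ would vanish on a plane, which is impossible.

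\qed

We fix $e_0$. By (i), for $e$ near $e_0$ the polynomial $p_0$ has exactly one zero $Z^0(s,e)$ in $s+\NN_s+ie$ close to $s+ie_0$. The map $Z^0$ parametrizes a neighbourhood of $S+ie_0$ in $\mathcal V$. For a real unit vector $\nu$ put
$$
F^0_\nu(s,e)=\nu\cdot\nabla p_0(Z^0(s,e)).
$$
Let $e^1,e^2,e^3$ be the coordinates of $e$, and let $\partial_s$ be the derivative with respect to arc length.

\begin{corollary}\label{transv}
There is $c_0>0$ such that, for all $\nu$ and $s$, one of the following holds at the point $(s,e_0)$. Either $|F^0_\nu|\ge c_0$, or for some $h\in\{1,2,3\}$ the real $2\times2$ matrix $(\partial_sF^0_\nu,\partial_{e^h}F^0_\nu)$ has an inverse of norm at most $c_0^{-1}$.
\end{corollary}

\pr
If $F^0_\nu(s,e_0)=0$, then $\nu=\pm\mathbf t$, and $\partial_sF^0_\nu\ne0$ by (ii). The differential of $\nu\cdot\nabla p_0$ on $\Pi$ is then a nonzero complex linear form, so it has real rank two. Hence one of the three matrices is invertible. The uniform bound follows by compactness.

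\qed

\section{Absence of eigenvalues for elliptic systems}\label{elliptic}

The following theorem is the main result of the paper.

\begin{theorem}\label{main}
Let $P_0(\zeta)=\sum_{|\alpha|=m}L^0_\alpha\zeta^\alpha$ be a constant elliptic $N\times N$ symbol on $\R^3$ with square-free determinant, and let $r>0$. There is $\delta=\delta(P_0,\Gamma,r)>0$ with the following property. Suppose that all coefficients of the system (\ref{L}) belong to $\OO_r$ and that
$$
|L_\alpha-L^0_\alpha|_r\le\delta\quad\mbox{for }|\alpha|=m .
$$
Then $L(k)$ is invertible for some $k\in\C^3$. In particular, the equation $Lu=0$ has no nonzero solution in $L^2(\R^3,\C^N)$.
\end{theorem}

The number $\delta$ does not depend on the lower order coefficients. For this reason the theorem applies to all values of a spectral parameter at once.

In this section the constants $C$ and $c$ depend only on $P_0$ and $r$. We write $o(1)$ for a quantity that tends to zero with $\delta$, uniformly in $L$ and in all variables. The first step is to solve the eikonal equation over the whole curve $S$.

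\begin{lemma}\label{kam}
If $\delta$ is small, there are a vector $e\in\R^3$ and Lipschitz maps on $S$,
$$
s\mapsto\zeta(s),\ \Omega(s)\in\C^3,\qquad s\mapsto\phi_s,\ \theta_s-\id\in\OO_{r/3},
$$
where $\phi_s$ is scalar and $\theta_s$ has values in $\C^3$, with the following properties.

(i) We have $\zeta(s)\in s+\NN_s+ie$ and
$$
\zeta(s)=s+ie_0+o(1),\qquad\Omega(s)=\nabla p_0(s+ie_0)+o(1).
$$
The Lipschitz constant of $\zeta$ is at most $C$. The norms and the Lipschitz constants of $\phi_s$ and $\theta_s-\id$ are $o(1)$.

(ii) The function $z_s=\zeta(s)+\nabla\phi_s$ satisfies
\begin{equation}\label{eik}
p(x,z_s(x))=0,\qquad \left(\partial_\zeta p(x,z_s(x))\cdot\nabla\right)\theta_s=\Omega(s).
\end{equation}

(iii) For every $\alpha>0$ the numbers $e^{\alpha|l|}|l\cdot\Omega(s)|$, with $s\in S$ and $l\in\Z^3\setminus\{0\}$, are bounded away from zero.
\end{lemma}

\pr
We run Arnold's iteration \cite{Ar} in the complex domain. At each step we move the vector $e$ so that the entire curve misses the resonances.

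Choose $\delta_0=C\delta$ so that $|p-p_0|\le\delta_0$ for $x\in T_r$ and $\dist(\zeta,S+ie_0)<1$. Put
$$
\delta_{j+1}=\delta_j^{3/2},\quad K_j=(\log\delta_j)^2,\quad \sigma_0=K_0^{-1},\quad\sigma_{j+1}=\sigma_jK_j^{-6},\quad r_j=\frac r2\cdot\frac{j+2}{j+1}.
$$
For small $\delta$ and all $j$ we have
\begin{equation}\label{scales}
|\log\sigma_{j+1}|\le C(\log K_j)^2,\qquad K_j(r_j-r_{j+1})\ge4|\log\delta_j| .
\end{equation}
We write $\Lambda_j$ for any quantity bounded by $C\sigma_{j+1}^{-C}$. This includes $K_j$ and $(r_j-r_{j+1})^{-1}$. By (\ref{scales}), $\Lambda_j\le\delta_j^{-1/4}$ when $\delta$ is small.

At stage $j$ we have the following objects:
\begin{itemize}
\item a vector $e_j\in\R^3$ and a smooth curve $\zeta_j(s)\in s+\NN_s+ie_j$, whose $\sigma_j$-neighbourhood in $\C^3$ we call $U_j$;
\item a holomorphic function $E_j$ on $U_j$ which vanishes on this curve;
\item a map $\Psi_j:T_{r_j}\times U_j\rightarrow T_r\times U_0$, which is a composition of time-one maps of holomorphic periodic Hamiltonians.
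\end{itemize}
They satisfy
\begin{equation}\label{ind}
\begin{array}{c}
p\circ\Psi_j(\theta,\zeta)=E_j(\zeta)+R_j(\theta,\zeta),\qquad|R_j|\le\delta_j,\\[2mm]
\|E_j-p_0\|_{C^2}\le\sum_{i<j}\delta_i^{1/2},\qquad\|\Psi_j-\id\|_{C^1}\le\sum_{i<j}\delta_i^{1/2},
\end{array}
\end{equation}
and $|\zeta_{i+1}-\zeta_i|\le\sigma_i/3$ for $i<j$. We start with $\zeta_0(s)=s+ie_0$, $E_0=p_0$ and $\Psi_0=\id$.

{\em The choice of $e_{j+1}$.} On the ball of radius $\sigma_j$ about $\zeta_j(s)$ we have $\nabla E_j=\nabla p_0(s+ie_0)+o(1)$. Let $\mathcal Q$ be the cube with centre $e_j$ and side $c\sigma_j$, with $c$ small. For $e\in\mathcal Q$, Lemma \ref{curve}(i) and the contraction principle give exactly one zero $Z(s,e)\in s+\NN_s+ie$ of $E_j$ within distance $\sigma_j/4$ of $\zeta_j(s)$. It depends smoothly on $(s,e)$. Differentiating the equations
$$
E_j(Z)=0,\qquad({\rm Re}\,Z-s)\cdot\mathbf t(s)=0,\qquad{\rm Im}\,Z=e,
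$$
we find that $dZ(s,e)=dZ^0(s,e_0)+o(1)$. Consequently the function $F_\nu=\nu\cdot\nabla E_j(Z)$ and its differential at $(s,e)$ differ by $o(1)$ from $F^0_\nu$ and its differential at $(s,e_0)$.

Divide $S$ into a fixed number of short arcs $J$, so that on $J\times\mathcal Q$ the pair $(F_\nu,dF_\nu)$ stays within $c_0/2$ of the value of $(F^0_\nu,dF^0_\nu)$ at one point of $J\times\{e_0\}$. Apply Corollary \ref{transv} at that point. In the first case $|F_\nu|\ge c_0/2$ on $J\times\mathcal Q$. In the second case fix the two coordinates of $e$ other than $e^h$. The map $(s,e^h)\mapsto F_\nu$ on the resulting rectangle multiplies distances by at least $c_0/2$, so the set where $|F_\nu|\le t$ has diameter at most $Ct$. For $t<c_0/2$ it follows that
$$
{\rm meas}\left\{e\in\mathcal Q:\min_{s\in S}|F_\nu(s,e)|\le t\right\}\le Ct\sigma_j^2 .
$$
Take $t=\sigma_jK_j^{-4}$ and $\nu=l/|l|$ for all $l\in\Z^3$ with $0<|l|\le K_j$. The union of these sets has measure at most $C\sigma_j^3/K_j$, which is less than the measure of $\mathcal Q$. Choose $e_{j+1}\in\mathcal Q$ outside the union, and let $U'$ be the $4\sigma_{j+1}$-neighbourhood of the curve $Z(\cdot,e_{j+1})$. Since $\nabla^2E_j$ is bounded,
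\begin{equation}\label{div}
|l\cdot\nabla E_j|\ge\tfrac12\sigma_jK_j^{-4}\quad\mbox{on }U',\qquad0<|l|\le K_j .
\end{equation}

{\em The change of variables.} On $T_{r_j}\times U'$ put
$$
W=\sum_{0<|l|\le K_j}\frac{\hat R_j(l,\zeta)}{i\,l\cdot\nabla E_j(\zeta)}e^{il\cdot\theta},\qquad E_{j+1}=E_j+\hat R_j(0,\cdot).
$$
Then $|W|\le\Lambda_j\delta_j$. Let $\Upsilon$ be the time-one map of the system $\dot\theta=\partial_\zeta W$, $\dot\zeta=-\partial_\theta W$. By the Cauchy estimates it is defined for $\theta\in T_{r_{j+1}}$ and $\zeta$ within $2\sigma_{j+1}$ of the curve $Z(\cdot,e_{j+1})$. On this set
$$
\|\Upsilon-\id\|_{C^1}+\|E_{j+1}-E_j\|_{C^2}\le\Lambda_j\delta_j .
$$
By Taylor's formula, $(E_j+R_j)\circ\Upsilon$ differs by at most $\Lambda_j\delta_j^2$ from
$$
E_j-\nabla E_j\cdot\partial_\theta W+R_j=E_{j+1}+\sum_{|l|>K_j}\hat R_j(l,\zeta)e^{il\cdot\theta}.
$$
By (\ref{scales}) the last sum is also at most $\Lambda_j\delta_j^2$. The function $E_{j+1}$ has a zero $\zeta_{j+1}(s)\in s+\NN_s+ie_{j+1}$ within $C\delta_j$ of $Z(s,e_{j+1})$, and this zero is smooth in $s$. With $\Psi_{j+1}=\Psi_j\circ\Upsilon$ all the conditions of stage $j+1$ hold.

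{\em The limit.} The estimates above show that the limits
$$
e=\lim e_j,\qquad\zeta(s)=\lim\zeta_j(s),\qquad\Omega(s)=\lim\nabla E_j(\zeta_j(s)),
$$
$$
(X_s(\theta),\Xi_s(\theta))=\lim\Psi_j(\theta,\zeta_j(s)),\qquad\theta\in T_{r/2},
$$
exist uniformly. Since $|\partial_s\zeta_j|\le C$, they are Lipschitz in $s$. By (\ref{ind}), the norms and the Lipschitz constants of $X_s-\id$ and $\Xi_s-\zeta(s)$ in $\OO_{r/2}$ are $o(1)$. Let $\theta_s$ be the inverse of $X_s$, defined on $T_{r/3}$.

Each $\Psi_j$ is exact symplectic. Hence the form $\Xi_s\cdot dX_s-\zeta(s)\cdot d\theta$ is closed and has zero periods, and the same is true of $(\Xi_s-\zeta(s))\cdot dX_s$. Thus $\Xi_s\circ\theta_s=\zeta(s)+\nabla\phi_s$ for a periodic function $\phi_s$ with mean zero. This gives (i).

The functions $R_j$ and their first derivatives tend to zero at the points $(\theta,\zeta_j(s))$. The map $\Psi_j$ carries the Hamiltonian vector field of $E_j+R_j$ to that of $p$. In the limit we obtain $p(X_s,\Xi_s)=0$ and $\partial_\zeta p(X_s,\Xi_s)=(\Omega(s)\cdot\partial_\theta)X_s$, which is (ii).

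Finally, $\zeta(s)$ lies in the set $U'$ of every stage, and $|\Omega(s)-\nabla E_j(\zeta(s))|\le2\delta_j^{1/2}$. By (\ref{div}), $|l\cdot\Omega(s)|\ge\sigma_{j+1}$ for $0<|l|\le K_j$. Since $K_{j+1}=\frac94K_j$, part (iii) follows from (\ref{scales}).

\qed

Next we solve the transport equation. The matrix $P_0(s+ie_0)$ has corank one, because its determinant vanishes and $\nabla p_0(s+ie_0)\ne0$. Let $v_0$ be a unit vector in its kernel and $u_0$ a unit vector orthogonal to its range. Complex line bundles over $S$ are trivial, so we may take $u_0,v_0$ smooth in $s$. Put
$$
P_s=P(x,z_s(x)),\qquad M_0=P_0(s+ie_0)+u_0v_0^*,\qquad M=P_s+u_0v_0^* .
$$
The constant matrix $M_0$ is invertible, and $M=M_0+o(1)$ on $T_{r/4}$. Define a column and a row by
$$
v=M^{-1}u_0,\qquad w=v_0^*M^{-1}.
$$
By (\ref{eik}) the matrix $P_s$ has a nonzero kernel. Any vector $f$ in it satisfies $Mf=(v_0^*f)u_0$, so it is a multiple of $v$, and $v_0^*v=wu_0=1$. It follows that
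\begin{equation}\label{alg}
P_sv=0,\qquad wP_s=0,\qquad P_sM^{-1}=I-u_0w .
\end{equation}
The adjugate of $P_s$ is a multiple of $vw$. The multiple is $\det M$, since $\det M=v_0^*({\rm adj}\,P_s)u_0$. Writing $P_s^{(j)}=\partial_{\zeta_j}P(x,z_s(x))$, we therefore have
\begin{equation}\label{jacobi}
\partial_{\zeta_j}p(x,z_s(x))=(\det M)\,wP_s^{(j)}v .
\end{equation}
Let
$$
B_s=\sum_{|\alpha|=m-1}L_\alpha z_s^\alpha+\frac1{2i}\sum_{j,h}\partial_{\zeta_j}\partial_{\zeta_h}P(x,z_s)\,\partial_j\partial_h\phi_s .
$$

\begin{lemma}\label{transport}
There are Lipschitz maps $s\mapsto g_s\in\OO_{r/7}$ and $s\mapsto\lambda(s)\in\C$, with $g_s$ scalar, such that for every $\eta\in\R^3$ the operator
$$
\mathcal T=\sum_jP_s^{(j)}\left(D_j+(D_jg_s)+\partial_j(\eta\cdot\theta_s)\right)+B_s
$$
satisfies
$$
(\det M)\,w\mathcal Tv=\Omega(s)\cdot\eta+\lambda(s).
$$
\end{lemma}

\pr
By (\ref{jacobi}) and (\ref{eik}) the left side equals $\Omega(s)\cdot\eta+\partial_\zeta p(x,z_s)\cdot Dg_s+f_s$, where
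$$
f_s=(\det M)\,w\Big(\sum_jP^{(j)}_sD_jv+B_sv\Big).
$$
The function $\tilde f_s=f_s\circ X_s$ is a Lipschitz function of $s$ with values in $\OO_{r/5}$. In the coordinates $\theta=\theta_s(x)$ the vector field $\partial_\zeta p(x,z_s)\cdot\nabla$ becomes $\Omega(s)\cdot\partial_\theta$. Let $\lambda(s)$ be the mean of $\tilde f_s$, let $\tilde f_{s,l}$ be its Fourier coefficients, and put
$$
g_s=-\sum_{l\ne0}\frac{\tilde f_{s,l}}{l\cdot\Omega(s)}\,e^{il\cdot\theta_s}.
$$
By Lemma \ref{kam}(iii) this series converges in $\OO_{r/7}$, and its difference quotients in $s$ are bounded there.

\qed

{\em Proof of Theorem \ref{main}.}
Fix a small $\rho>0$, depending only on $P_0$, such that the nearest point $s=s(\xi)\in S$ is a smooth function of $\xi$ for $\dist(\xi,S)<3\rho$. Let $\chi$ be a smooth function on $\R^3$ which equals $1$ for $\dist(\xi,S)\le\rho$ and $0$ for $\dist(\xi,S)\ge2\rho$. Put
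$$
y=\xi-{\rm Re}\,\zeta(s)\in\NN_s,\qquad \psi(x,\xi)=\chi(\xi)\left(\phi_s(x)+y\cdot(\theta_s(x)-x)\right).
$$
As a map from $\R^3$ to $\OO_{r/3}$, the function $\psi$ has norm and Lipschitz constant $o(1)$.

We take $k=k_0+i\tau e$, where $\tau$ is large and $k_0\in\R^3$. From now on the constants in $O(\cdot)$ may depend on $L$, but not on $\tau$, $k_0$ or $n$.

First we choose $k_0$. Consider the set of $\xi$ such that
$$
\dist(\xi,S)<\rho,\qquad|\tau\,\Omega(s)\cdot y+\lambda(s)|<\tau^{-2/3}.
$$
By Lemma \ref{curve}(i) it meets each normal disc in a set of area $O(\tau^{-10/3})$. Its dilation by $\tau$ therefore has volume $O(\tau^{-1/3})<1$, and misses some translate $k_0+\Z^3$. With this $k_0$, each of the points $\xi_n=(n+k_0)/\tau$, $n\in\Z^3$, satisfies
\begin{equation}\label{kappa}
|\tau\,\Omega(s)\cdot y+\lambda(s)|\ge\tau^{-2/3}\quad\mbox{if }\dist(\xi_n,S)<\rho .
\end{equation}
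Here and below $s$ and $y$ are evaluated at $\xi_n$.

Now put
$$
\Phi_n=i\tau\psi(\cdot,\xi_n)+\chi(\xi_n)g_s .
$$
Only finitely many $\Phi_n$ are nonzero, and
\begin{equation}\label{lip}
|\Phi_n-\Phi_{n'}|_{r/10}\le\left(o(1)+O(\tau^{-1})\right)|n-n'| .
\end{equation}
Let $Z_n(x)=\xi_n+ie+\nabla_x\psi(x,\xi_n)$ and
$$
L_n=\tau^{-m}e^{-in\cdot x-\Phi_n}L(k)e^{in\cdot x+\Phi_n}=\tau^{-m}L\left(x,D+\tau Z_n+\chi(\xi_n)(Dg_s)\right).
$$
By the Cauchy estimates,
\begin{equation}\label{Ln}
L_n=P(x,Z_n)+O\left(\tau^{-1}(1+|\xi_n|)^{m-1}\right)
\end{equation}
as operators from $\OO_{r/8}$ to $\OO_{r/10}$. We shall find matrices $A_n\in\OO_{r/8}$ for which $L_nA_n$ is close to $I$ in $\OO_{r/10}$. Let $Y$ be a large number, to be fixed later. There are three cases.

{\em Case 1: $\dist(\xi_n,S)\ge\rho$.} We have $Z_n=\xi_n+ie_0+o(1)$. For small $\delta$ the matrix $A_n=P(x,Z_n)^{-1}$ exists and is bounded by $C(1+|\xi_n|)^{-m}$. By (\ref{Ln}), $L_nA_n=I+O(\tau^{-1})$.

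{\em Case 2: $\dist(\xi_n,S)<\rho$ and $\tau|y|\ge Y$.} Here $Z_n=z_s+\nabla(y\cdot\theta_s)$. By (\ref{eik}),
$$
|p(x,Z_n)-\Omega(s)\cdot y|\le C|y|^2 .
$$
Since $|y|\le\rho+o(1)$ and $\rho$ is small, Lemma \ref{curve}(i) gives $|p(x,Z_n)|\ge c|y|$. The matrix $A_n=P(x,Z_n)^{-1}$ is therefore bounded by $C/|y|$, and $L_nA_n=I+O(Y^{-1})$, with a constant independent of $Y$.

{\em Case 3: $\dist(\xi_n,S)<\rho$ and $\tau|y|<Y$.} In this case the constants in $O(\cdot)$ may also depend on $Y$. Put $\eta=\tau y$ and $\kappa=\Omega(s)\cdot\eta+\lambda(s)$. Then $\tau Z_n=\tau z_s+\nabla(\eta\cdot\theta_s)$, and
$$
L_n=P_s+\tau^{-1}\mathcal T+O(\tau^{-2}).
$$
By Lemma \ref{transport} the row $w$ annihilates $\mathcal Tv-\kappa u_0/\det M$. Hence, by (\ref{alg}), the vector
\begin{equation}\label{amp}
\tilde v=v-\tau^{-1}M^{-1}\Big(\mathcal Tv-\frac{\kappa}{\det M}u_0\Big)
\end{equation}
satisfies
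\begin{equation}\label{Lamp}
L_n\tilde v=\frac{\kappa}{\tau\det M}u_0+O(\tau^{-2}).
\end{equation}
We set
\begin{equation}\label{An}
A_n=\Big(I+\frac{\tau\det M_0}{\kappa}\,\tilde vv_0^*\Big)M_0^{-1}.
\end{equation}
By (\ref{kappa}), $\tau|\kappa|\ge\tau^{1/3}$. Therefore
$$
L_nA_n=\Big(P_s+\frac{\det M_0}{\det M}u_0v_0^*\Big)M_0^{-1}+O(\tau^{-1/3})=I+o(1)+O(\tau^{-1/3}).
$$

Let $\beta=\beta(r/10)$ be the number from Lemma \ref{basis}. Fix $\delta$ so that the terms $o(1)$ in (\ref{lip}) and in Case 3 are less than $\beta/2$. This choice does not depend on $L$. Given $L$, take $Y$ large, and then $\tau$ large. Then $\Phi_n$ and $Q_n=L_nA_n-I$ satisfy the hypotheses of Lemma \ref{basis}. Since
$$
L(k)\left(\tau^{-m}e^{in\cdot x+\Phi_n}A_n\right)=e^{in\cdot x+\Phi_n}(I+Q_n),
$$
the range of $L(k)$ is dense.

The operator $P_0(D):H^m\rightarrow L^2$ is Fredholm of index zero. The operator $L(k)$ differs from it by a compact operator and an operator of norm at most $C\delta$, so it is also Fredholm of index zero. Hence $L(k)$ is invertible. The last assertion follows from Proposition \ref{thomas}(i).

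\qed

\section{Maxwell and elasticity operators: reduction from elliptic systems}\label{reduction}

We return to the system $L_\omega$ of Section \ref{extension}.

\begin{theorem}\label{maxwell}
Suppose that $\eps_0$ and $\mu_0$ are not proportional. For every $r>0$ there is $\delta>0$ such that the Maxwell operator of every $(r,\delta)$-modulation of $(\eps_0,\mu_0)$ has purely absolutely continuous spectrum.
\end{theorem}

\pr
Choose $G_1,G_2$ so that no two of the matrices $\eps_0,\mu_0,G_1,G_2$ are proportional. Let $P_0$ be the symbol of $\mathcal D(\eps_0,G_1)\oplus\mathcal D(\mu_0,G_2)$. By (\ref{det}) its determinant is the product of the four corresponding quadratic forms. They are positive definite, and a nondegenerate quadratic form in three variables is irreducible. So $P_0$ is elliptic and its determinant is square-free.

By (\ref{class}), the coefficients of $L_\omega$ belong to $\OO_{r/2}$, and the leading ones are within $C\delta$ of those of $P_0$. Theorem \ref{main} applies to all $\omega$ with the same $\delta$. Hence $\mathcal M$ has no eigenvalues. Singular continuous spectrum was excluded in Section \ref{extension}.

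\qed

For example, the theorem applies to nonmagnetic media, $\mu=I$, whose permittivity is a weak analytic modulation of that of any uniaxial or biaxial crystal.

Now let $\mathsf C_{ijhl}(x)$ be a periodic elasticity tensor, real and positive definite with the usual symmetries, and let $\varrho(x)>0$ be a periodic density. The elasticity operator
$$
(\mathcal Eu)_i=-\varrho^{-1}\sum_{j,h,l}\partial_j\left(\mathsf C_{ijhl}\,\partial_lu_h\right)
$$
is selfadjoint in $L^2(\R^3,\varrho\,dx)$. Call a constant tensor $\mathsf C^0$ {\em simple} if the determinant of the matrix $\big(\sum_{j,l}\mathsf C^0_{ijhl}\zeta_j\zeta_l\big)_{i,h}$ is square-free.

The tensors that are not simple lie in a proper algebraic subset. Indeed, having a repeated factor is an algebraic condition. It fails for the cubic crystal with Voigt constants $c_{11}=3$, $c_{12}=-1$, $c_{44}=1$, whose determinant is $\prod_i(\zeta\cdot\zeta+2\zeta_i^2)$.

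\begin{theorem}\label{elast}
Let $\mathsf C^0$ be simple and let $r>0$. There is $\delta>0$ such that $\mathcal E$ has purely absolutely continuous spectrum whenever $\mathsf C=a\hat{\mathsf C}$, where $a$ is a positive scalar function, $a^{\pm1},\varrho,\hat{\mathsf C}\in\OO_r$, and $|\hat{\mathsf C}-\mathsf C^0|_r\le\delta$.
\end{theorem}

\pr
Apply Theorem \ref{main}, with $r/2$ in place of $r$, to the systems $a^{-1}\varrho(\mathcal E-\omega^2)$. Then use Proposition \ref{thomas}(ii).

\qed

\section{An extension to multiple characteristics}

When the characteristics are multiple, the transport equation becomes a matrix equation, and lower order terms can matter. In dimension two they produce the flat bands of twisted bilayer graphene \cite{BEWZ}. Our proof still works if the extra terms do not enter the transport equation.

\begin{theorem}\label{ext}
Let $L$ satisfy the hypotheses of Theorem \ref{main}. Let
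$$
\tilde L={\rm diag}(L,\ldots,L)+(V_{ij}),
$$
where the blocks $V_{ij}$ are $N\times N$ operators of order at most $m-1$ with coefficients in $\OO_r$. Denote their symbols of degree $m-1$ by $V_{ij}(x,\zeta)$. Suppose that at every point $(x,\zeta)\in T_r\times\C^3$ where $p=0$ and $\partial_\zeta p\ne0$,
\begin{equation}\label{null}
wV_{ij}(x,\zeta)v=0\quad\mbox{whenever}\quad P(x,\zeta)v=0,\quad wP(x,\zeta)=0 .
\end{equation}
Then the equation $\tilde Lu=0$ has no nonzero square integrable solution on $\R^3$.
\end{theorem}

\pr
We keep $k$ and $\Phi_n$, and define $\tilde L_n$ in the same way as $L_n$. In Cases 1 and 2 we use block diagonal amplitudes, and the terms $V_{ij}$ go into the remainder in (\ref{Ln}).

In Case 3, for each $j$ we replace (\ref{amp}) by the vector whose $i$-th block is
$$
\delta_{ij}\tilde v-\tau^{-1}M^{-1}V_{ij}(x,z_s)v .
$$
By (\ref{alg}) and (\ref{null}), $P_sM^{-1}V_{ij}v=V_{ij}v$. So the new terms of order $\tau^{-1}$ cancel, and $\tilde L_n$ maps this vector to the right side of (\ref{Lamp}) placed in the $j$-th block, up to $O(\tau^{-2})$. We use this vector in (\ref{An}) to form the $j$-th block column of $A_n$. The number $\beta$ of Lemma \ref{basis} does not depend on the size of the matrices, and the rest of the proof is unchanged.

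\qed

This covers the media with scalar impedance, in which $\eps(x)$ and $\mu(x)$ are proportional at every point.

\begin{corollary}\label{imped}
For every $\eps_0$ and $r>0$ there is $\delta>0$ such that the Maxwell operator of every $(r,\delta)$-modulation of $(\eps_0,\eps_0)$ with $\hat\eps=\hat\mu$ has purely absolutely continuous spectrum.
\end{corollary}

\pr
Put $\gamma=\hat\eps=\hat\mu$, and take $L=\mathcal D(\gamma,G)$ with $G$ positive definite and not proportional to $\eps_0$. Let $q_1=\frac12\nabla\log a$ and $q_2=\frac12\nabla\log b$, and define
$$
V_{jj}(E,\varphi)=(-q_j\times E-\varphi\,Gq_j,\ q_j\cdot\gamma E),\qquad j=1,2,
$$
$$
V_{21}(E,\varphi)=-V_{12}(E,\varphi)=(i\omega\sqrt{ab}\,\gamma E,\ 0).
$$
All coefficients belong to $\OO_{r/2}$. If $\mathcal M(E,H)=\omega(E,H)$, then $\tilde L$ annihilates $(\sqrt aE,0,\sqrt bH,0)$. It remains to check (\ref{null}). At the points in question exactly one factor in (\ref{det}) vanishes.

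Suppose that $\zeta\cdot G\zeta=0$. Up to a scalar, $w=(\zeta,0)$, and $v=(E,\varphi)$ with $\zeta\times E=\varphi\,G\zeta$ and $\zeta\cdot\gamma E=0$. Then $wV_{jj}v=q_j\cdot(\zeta\times E-\varphi\,G\zeta)=0$, and $wV_{21}v$ is a multiple of $\zeta\cdot\gamma E=0$.

Suppose that $\zeta\cdot\gamma\zeta=0$. Up to scalars, $v=(\zeta,0)$ and $w=(w',1)$ with $w'\times\zeta+\gamma\zeta=0$. Then $wV_{jj}v=q_j\cdot(w'\times\zeta+\gamma\zeta)=0$, and $wV_{21}v$ is a multiple of $w'\cdot\gamma\zeta=-w'\cdot(w'\times\zeta)=0$.

\qed

Finally, let $\mathsf g\in\OO_r$ be a periodic Riemannian metric. Let $\mathcal W$ be its two-component Dirac operator, written in the frame $\mathsf g^{-1/2}$ and coupled to a real magnetic potential from $\OO_r$.

\begin{corollary}
For every $r>0$ there is $\delta>0$ such that, if $|\mathsf g-I|_r\le\delta$, then for all scalar $\mathsf v,\mathsf m\in\OO_r$ that are real on $\R^3$ the Dirac operator
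$$
\left(
\begin{array}{cc}
\mathcal W+\mathsf v & \mathsf m\\
\mathsf m & -\mathcal W+\mathsf v
\end{array}\right)
$$
has purely absolutely continuous spectrum.
\end{corollary}

\pr
Subtract the spectral parameter and change the sign of the second row. This gives an operator $\tilde L$ with $L=\mathcal W$ and scalar blocks $V_{ij}$. The symbol $P$ of $\mathcal W$ is a traceless $2\times2$ matrix with determinant $-\zeta\cdot\mathsf g^{-1}\zeta$. Where $P$ is singular and nonzero, its kernel equals its range, so $wv=0$. Now apply Theorem \ref{ext}, with $r/2$ in place of $r$, and Proposition \ref{thomas}(ii).

\qed

\end{document}
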